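\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{nota}{Notation and Terminology}
\numberwithin{equation}{section}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\N}{N}

\begin{document}

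\title[Dense orbits and the automorphism factor]
{Surjective endomorphisms of projective varieties: dense orbits and the automorphism factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A surjective endomorphism $f$ of a projective variety $X$ in characteristic zero has a largest rational quotient $Y$ on which it acts as an automorphism. We show that the totally invariant proper subvarieties dominating $Y$ are never Zariski-dense in $X$. We deduce that $f$ has a Zariski-dense orbit if and only if the automorphism of $Y$ has one. Thus, in every dimension and with arbitrary singularities, the Zariski-dense orbit conjecture for endomorphisms is equivalent to the case of automorphisms, and it holds for all primitive non-isomorphic endomorphisms. Over $\overline{\Q}$, the same method proves the conjecture for automorphisms which act semisimply on the N\'eron--Severi space and whose first dynamical degree is at least the second.
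\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field $\bk$ is algebraically closed and has characteristic zero. Varieties and subvarieties are irreducible. Our first result isolates the invertible part of an endomorphism and controls what is left.

\begin{theorem}\label{thm:str}
Let $f\colon X\to X$ be a surjective endomorphism of a normal projective variety. Then there are a normal projective variety $Y$, an automorphism $g$ of $Y$ and a dominant rational map $\pi\colon X\dashrightarrow Y$ with $\pi\circ f=g\circ\pi$, such that:
\begin{enumerate}[label=(\arabic*)]
\item $\pi^*\bk(Y)=\bigcap_{n\ge0}(f^n)^*\bk(X)$, and this field is algebraically closed in $\bk(X)$.
\item The subvarieties $Z\subsetneq X$ which dominate $Y$ and satisfy $f^{-1}(Z)=Z$ all lie in one proper Zariski-closed subset of $X$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:factor}
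We call $(Y,g)$ the \emph{automorphism factor} of $(X,f)$. For non-normal $X$ we use the factor of the normalisation. By (1), any equivariant dominant rational map from $X$ to a variety with a birational self-map factors through $\pi$. In particular, $(Y,g)$ is unique up to birational conjugation, and $f$ and $g$ have the same invariant rational functions. Moreover $\dim Y<\dim X$ exactly when $\deg f\geq 2$, and the factor of $f^m$ is $(Y,g^m)$.
\end{remark}

Theorem~\ref{thm:str} is aimed at the following conjecture of Medvedev--Scanlon \cite{MS} and Amerik--Bogomolov--Rovinsky \cite{ABR}, which extends a conjecture of S.-W.~Zhang \cite{Zh}. We state it for morphisms.

\begin{conjecture}\label{conj}
Let $f$ be a surjective endomorphism of a projective variety $X$ over $\bk$. If the field $\bk(X)^f$ of invariant rational functions is $\bk$, then the orbit $O_f(x)=\{f^n(x): n\ge0\}$ of some $x\in X(\bk)$ is Zariski-dense.
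\end{conjecture}

Xie \cite{Xi} proved it for smooth surfaces, and Jia--Xie--Zhang \cite{JXZ} for all surfaces. Both proofs classify the non-isomorphic endomorphisms and go through the list. Our main theorem removes the non-invertible part of the problem in all dimensions, without any classification.

\begin{theorem}\label{thm:main}
Let $f$ be a surjective endomorphism of a projective variety $X$, with automorphism factor $(Y,g)$. Then $f$ has a Zariski-dense orbit if and only if $g$ has one. In that case, if $\deg f\ge2$, every dense open subset of $X$ contains infinitely many pairwise disjoint Zariski-dense orbits.

In particular, Conjecture~\ref{conj} holds for $(X,f)$ if and only if it holds for $(Y,g)$. If it holds for automorphisms in dimension $<d$, then it holds for all endomorphisms of degree $\geq 2$ in dimension $d$.
\end{theorem}

Nothing is assumed here about the singularities of $X$, the ramification of $f$, or the dynamical degrees $\lambda_i(f)$. For automorphisms themselves we prove:

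\begin{theorem}\label{thm:aut}
Let $f$ be an automorphism of a normal projective variety $X$ of dimension $d\geq 2$ over $\overline{\Q}$, such that $f^*$ is diagonalisable on $\N^1(X)\otimes\mathbb{C}$. Suppose that $\lambda_1(f)\ge\lambda_2(f)$ or $\lambda_{d-1}(f)\ge\lambda_{d-2}(f)$. Then Conjecture~\ref{conj} holds for $(X,f)$.
\end{theorem}

Recall that $f$ is \emph{primitive} if no iterate has an equivariant dominant rational map to a variety $X'$ with $0<\dim X'<\dim X$. It is \emph{int-amplified} if $f^*H-H$ is ample for some ample divisor $H$.

\begin{corollary}\label{cor}
With the notation of Theorem~\ref{thm:main}, Conjecture~\ref{conj} holds for $(X,f)$ in each of the following cases.
\begin{enumerate}[label=(\arabic*)]
\item $Y$ is a point. This covers all primitive $f$ with $\deg f\ge2$, and all polarized or int-amplified $f$.
\item $\dim Y\le2$. This covers all $f$ with $\deg f\ge2$ on possibly singular threefolds.
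\item $Y$ is an abelian variety.
\item $\bk=\overline{\Q}$, and either $\dim Y=3$ and $\lambda_1(g)>1$, or $(Y,g)$ is as in Theorem~\ref{thm:aut}.
\end{enumerate}
\end{corollary}

\noindent\textbf{Ingredients of the proof.}
The arithmetic step combines two standard tools, $p$-adic interpolation of orbits \cite{Am,BGT,Po} and Hilbert's irreducibility theorem, both of which also appear in \cite{Xi}. They produce points whose orbit closure is \emph{totally} invariant under a fixed iterate of $f$. The main work is to show that such a closure is all of $X$, which is Theorem~\ref{thm:str}(2).

Fix an ample divisor $H$. For a single subvariety $Z$, a basis of $H^0(lH)$ adapted to the order of vanishing along $Z$ gives a divisor whose multiplicity along $Z$ is a definite fraction of the largest possible one. This device is familiar from Diophantine approximation \cite{CZ} and from K-stability \cite{FO,BJ}. We instead take the determinant of a basis along the fibres of $f^n$. It does not depend on the basis, so it has large multiplicity along many totally invariant subvarieties at once. A dimension count shows that this cannot happen for a dense family.

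Replacing fibres by orbits turns the determinant into a Casoratian and gives the result below, on which Theorem~\ref{thm:aut} rests. Put $\Lambda(f)=\max_i\lambda_i(f)$.

\begin{theorem}\label{thm:entropy}
Let $f$ be an automorphism of a normal projective variety $X$ with $\bk(X)^f=\bk$, such that $f^*$ is diagonalisable on $\N^1(X)\otimes\mathbb{C}$. Then the subvarieties $Z\subsetneq X$ with $f(Z)=Z$ and $\Lambda(f|_Z)\geq\Lambda(f)$ all lie in one proper Zariski-closed subset.
\end{theorem}

\begin{remark}
We list the closest earlier results.
\begin{enumerate}[label=(\arabic*)]
\item Conjecture~\ref{conj} is known for uncountable $\bk$ \cite{AC}, for abelian varieties \cite{GS} and for surfaces \cite{Xi,JXZ}.
\item Over $\overline{\Q}$, it is known when $\lambda_1$ is strictly larger than the other dynamical degrees \cite{JSXZ,MW}, and for birational maps with $\lambda_1>\lambda_3$ \cite{MX}. Theorem~\ref{thm:aut} allows, for example, $\lambda_1=\dots=\lambda_{d-1}$.
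\item For non-isomorphic endomorphisms of smooth threefolds, Meng--Zhang \cite{MZ3} reduced the conjecture to terminal threefolds with only Fano contractions.
\item Finiteness of totally invariant \emph{hypersurfaces}, in the absence of invariant functions, is due to Cantat \cite{Ca}; see also \cite{BRS}. In higher codimension, finiteness is known for endomorphisms of $\PP^d$ of degree $\geq2$ \cite{DS} and for int-amplified endomorphisms \cite{MZ1}. Theorem~\ref{thm:str}(2) needs no such positivity.
\end{enumerate}
\end{remark}

\begin{remark}
We do not prove Conjecture~\ref{conj} for all automorphisms, nor the adelic refinement studied in \cite{Xi,JXZ}. The condition on $\Lambda$ in Theorem~\ref{thm:entropy} cannot be dropped. Indeed, let $\varphi$ be an automorphism of a surface $S$ with $\lambda_1(\varphi)>1$. Then $\varphi\times\varphi$ has no non-constant invariant function, while the graphs of the $\varphi^n$ are invariant and have dense union in $S\times S$.
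\end{remark}

\section{Preliminaries}

\begin{nota}
Let $W$ be a normal projective variety of dimension $r\ge1$ over a field of characteristic zero, not necessarily algebraically closed. Let $Z\subsetneq W$ be a subvariety not contained in the singular locus. Divisors are $\Q$-Cartier $\Q$-divisors.

\smallskip
\begin{tabular}{ll}
$\N^1(W)$ & real divisor classes modulo numerical equivalence\\
$\sim_{\Q}$ & $\Q$-linear equivalence\\
$\mult_Z$ & the order of vanishing in the regular local ring $\cO_{W,Z}$\\
$T(B,Z)$ & $\sup\{\mult_ZD : 0\le D\sim_{\Q}B\}$, for an ample divisor $B$
\end{tabular}
\smallskip

\noindent
Here $\mult_Z$ is a valuation, and $0<T(B,Z)<\infty$.
\end{nota}

Let $h$ be a surjective endomorphism of a normal projective variety $X$ of dimension $d$ over $\bk$. Then $h$ is finite, and the norm of Cartier divisors satisfies $\Nm_h\circ\, h^*=\deg h$. As $h^*$ is bijective on $\Pic(X)\otimes\Q$ (cf.~\cite[Proposition 3.7]{MZ2}), we get
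\begin{equation}\label{eq:norm}
h^*\Nm_h(H)\sim_{\Q}(\deg h)H\qquad\text{for every Cartier divisor }H.
\end{equation}
For $H$ ample, put $\deg_i(h)=(h^*H)^i\cdot H^{d-i}$ and $\lambda_i(h)=\lim_n\deg_i(h^n)^{1/n}$. The $\lambda_i$ are birational invariants and are log-concave in $i$. The sequence $\deg_i(h^n)$ is submultiplicative up to a constant \cite{Da}, so
\begin{equation}\label{eq:deg}
\deg_i(h^n)\ge c\,\lambda_i(h)^n\qquad\text{for some }c>0\text{ and all }n.
\end{equation}
Passing to the normalisation, this holds for non-normal $X$ too.

The next two lemmas involve no dynamics. All subvarieties in them are proper and meet the regular locus. The first is a crude form of the comparison between the invariants $S$ and $T$ in \cite{BJ}.

\begin{lemma}\label{lem:basis}
Let $B$ be ample on $W$. For $l$ large and divisible, $H^0(W,lB)$ has a basis $s_1,\dots,s_M$ with
\[
\frac1{lM}\sum_{i=1}^M\mult_Z s_i\ \ge\ 2^{-r-2}\,T(B,Z).
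\]
\end{lemma}

\begin{proof}
Choose $0\le D\sim_{\Q}B$ with $\mult_ZD>T(B,Z)/2$, and let $s\in H^0(\frac l2B)$ have divisor $\frac l2D$. The subspace $s\cdot H^0(\frac l2B)$ has dimension $(2^{-r}+o(1))M$. Its elements have multiplicity at least $\frac l2\mult_ZD$ along $Z$. Extend a basis of it.
\end{proof}

\begin{lemma}\label{lem:count}
Let $B$ be ample on $W$ and $c\in\Q_{>0}$. Suppose that subvarieties $Z_1,\dots,Z_N$ and effective divisors $D_1,\dots,D_N\sim_{\Q}B$ satisfy
\[
\mult_{Z_i}D_i=0,\qquad \mult_{Z_j}D_i\ge c\,T(B,Z_j)\quad\text{for } j<i.
\]
Then $N\le(1+2/c)^r$.
\end{lemma}

\begin{proof}
Let $a$ be large and divisible, put $b=ac/2$, and let $s_i\in H^0(aB)$ have divisor $aD_i$. We claim that
\[
H^0(bB)^{\oplus N}\longrightarrow H^0((a+b)B),\qquad (u_i)\longmapsto\sum_i s_iu_i,
\]
is injective. Indeed, let $j$ be the least index with $u_j\ne0$. For $i>j$ we have
\[
\mult_{Z_j}(s_ju_j)\le b\,T(B,Z_j)<ac\,T(B,Z_j)\le\mult_{Z_j}(s_iu_i),
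\]
so the sum is nonzero. Compare dimensions and let $a\to\infty$.
\end{proof}

\begin{lemma}\label{lem:indep}
Let $K\supseteq K_1\supseteq K_2\supseteq\cdots$ be fields with intersection $F$. If $u_1,\dots,u_M\in K$ are linearly independent over $F$, they are so over $K_n$ for large $n$.
\end{lemma}

\begin{proof}
Let $R_n\subseteq K_n^M$ be the space of $K_n$-linear relations among the $u_i$. Then $K_n\otimes_{K_{n+1}}R_{n+1}\subseteq R_n$, with equality for large $n$ by dimension. So the reduced echelon basis of $R_n$ is eventually independent of $n$. Its entries lie in $F$, hence it is empty.
\end{proof}

\section{Proof of Theorem~\ref{thm:str}}

In this section $f$ is a surjective endomorphism of a normal projective variety $X$. Put
\[
K=\bk(X),\qquad K_n=(f^n)^*K,\qquad F=\bigcap_nK_n,\qquad r=\operatorname{tr.deg}(K/F).
\]
The field $F$ is the largest inversive difference subfield of $(K,f^*)$; compare \cite{Co,CH}. We regularise it on a Chow variety, in the spirit of Nakayama's Chow reduction \cite{Na}.

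\begin{proof}[Proof of Theorem~\ref{thm:str}(1)]
Since $f^*$ is injective, $f^*F=F$. The algebraic closure $F'$ of $F$ in $K$ is finite over $F$. We have $f^*F'\subseteq F'$ and $[f^*F':F]=[F':F]$. Hence $f^*F'=F'$, and so $F'=F$.

Thus $F$ defines a dominant rational map $\pi\colon X\dashrightarrow Y$ with geometrically integral generic fibre, and $f$ induces a birational self-map $g$ of $Y$. For general $y$, let $X_y\subseteq X$ be the closure of the fibre. The map $y\mapsto[X_y]$ to $\Chow_r(X)$ is birational onto its image. We take for $Y$ the normalisation of the closure of this image.

Since $g$ is birational, $f_*[X_y]=(\deg f)[X_{g(y)}]$ for general $y$. Push the universal cycle over $Y$ forward by $f$, or multiply it by $\deg f$. This gives two morphisms $c_1,c_2\colon Y\to\Chow_r(X)$ (cf.~\cite[I.3, I.6]{Ko}), and $c_1=c_2\circ g$ as rational maps. The morphism $c_2$ is finite and generically injective, so it is the normalisation of its image. The morphism $c_1$ maps the normal variety $Y$ onto the same image, so it lifts through $c_2$. Therefore $g$ is a morphism. As a surjective endomorphism it is finite. Being also birational, it is an automorphism.
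\end{proof}

The endomorphism $f\times g$ preserves the graph of $\pi$, so $f$ lifts to the normalisation $X'$ of that graph. Suppose $f^{-1}(Z)=Z$ and $Z$ meets the domain of $\pi$. Then the generic point of $Z$ is its own only preimage. The same holds for the strict transform of $Z$ in $X'$, which is therefore totally invariant by the going-down theorem. So we may replace $X$ by $X'$.

\emph{For the rest of this section, $\pi\colon X\to Y$ is a morphism.} Let $W$ be its generic fibre, a normal projective variety of dimension $r$ over $F$ with function field $K$. Let $\mathcal Z$ be the set of subvarieties $Z\subsetneq X$ such that $\pi(Z)=Y$, $f^{-1}(Z)=Z$, and $X$ is smooth and $f$ is \'etale at the generic point of $Z$. We view each $Z\in\mathcal Z$ also as a subvariety of $W$, so that $\cO_{W,Z}=\cO_{X,Z}$. The next proposition is the key step.

\begin{proposition}\label{prop:det}
Assume $r\geq1$, and let $H$ be very ample on $X$. For every finite set $S\subseteq\mathcal Z$ there is an effective divisor $D\sim_{\Q}H|_W$ on $W$ with
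\[
\mult_ZD\ge2^{-r-2}\,T(H|_W,Z)\qquad\text{for all }Z\in S.
\]
\end{proposition}

\begin{proof}
We may assume that $H$ is effective and contains no member of $S$. Choose $l$ so that Lemma~\ref{lem:basis} applies to every $Z\in S$. Regard $V=H^0(W,lH)$ as an $F$-subspace of $K$, with basis $u_1,\dots,u_M$.

\smallskip\noindent\textbf{Step 1: the determinant.}
By Lemma~\ref{lem:indep}, fix $n$ such that the $u_i$ are linearly independent over $K_n$. Put $h=f^n$ and $\delta=\deg h$. Let $\Omega$ be a Galois closure of $K/K_n$, with group $\Gamma$. Let $\Sigma$ be the set of the $\delta$ embeddings $K\to\Omega$ over $K_n$. Since $K\otimes_{K_n}\Omega=\Omega^\Sigma$, the matrix $(\tau u_i)_{\tau\in\Sigma,\,i\le M}$ has rank $M$. Choose $\tau_1,\dots,\tau_M\in\Sigma$ with
\[
\Delta:=\det(\tau_ju_i)\ne0,\qquad\text{and put}\qquad w:=\prod_{\gamma\in\Gamma}\gamma\Delta\in K_n^\times.
\]
The $\tau_j$ are $F$-linear. Hence \emph{a change of $F$-basis of $V$ multiplies $w$ by an element of $F^\times$}, and the divisor
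\[
D:=\frac{1}{lM|\Gamma|}\dv(w)+\frac1\delta\,\bigl(h^*\Nm_h(H)\bigr)\big|_W
\]
on $W$ is independent of the basis. By \eqref{eq:norm}, $D\sim_{\Q}H|_W$.

\smallskip\noindent\textbf{Step 2: $D$ is effective.}
Since $g$ is an automorphism, $h$ restricts to a finite morphism of schemes $W\to W$. Cover $W$ by affine open sets $U$ such that $H$ has an equation $\varphi$ on $h^{-1}(U)$. The ring $A=h^*\cO(U)$ is normal with fraction field $K_n$. Each $\varphi^lu_i$ is regular on $h^{-1}(U)$, hence integral over $A$. Therefore $\Delta\prod_j(\tau_j\varphi)^l$ is integral over $A$. Take the product of its conjugates. As $\Gamma$ is transitive on $\Sigma$, we obtain
\[
w\cdot\Nm_{K/K_n}(\varphi)^{\,lM|\Gamma|/\delta}\in A.
\]
This element is an equation of $lM|\Gamma|D$ on $h^{-1}(U)$.

\smallskip\noindent\textbf{Step 3: multiplicities.}
Fix $Z\in S$, with local ring $(\cO,\fm)$. Put $\cO_n=h^*\cO\subseteq K_n$ and $\fm_n=h^*\fm$. The generic point of $Z$ is its own only preimage under $h$. So $\cO$ is finite over $\cO_n$, and $h^*\Nm_h(H)$ does not contain $Z$. Moreover $h$ is \'etale at this point, so $\fm=\fm_n\cO$.

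Let $\widetilde\cO$ be the integral closure of $\cO_n$ in $\Omega$. If $u\in\fm^a=\fm_n^a\cO$, then $\tau u\in\fm_n^a\widetilde\cO$ for every $\tau\in\Sigma$. Put $a_i=\mult_Zu_i$. Expanding the determinant gives
\[
w\in\fm_n^{|\Gamma|(a_1+\dots+a_M)}\,\widetilde\cO.
\]
Any extension of $\mult_Z$ to $\Omega$ is nonnegative on $\widetilde\cO$ and at least $1$ on $\fm_n$. Hence
\[
\mult_ZD\ \ge\ \frac1{lM}\sum_i\mult_Zu_i .
\]
The left side does not depend on the basis. So for each $Z\in S$ separately we may use the basis given by Lemma~\ref{lem:basis}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:str}(2)]
If $r=0$, no proper subvariety dominates $Y$. Let $r\ge1$ and suppose the assertion fails. Then the members of $\mathcal Z$ have dense union in $X$, and hence in $W$. Given $Z_1,\dots,Z_{i-1}\in\mathcal Z$, let $D_i$ be the divisor of Proposition~\ref{prop:det} for this finite set. By density, choose $Z_i\in\mathcal Z$ not contained in $\Supp D_i$. The process never stops, contradicting Lemma~\ref{lem:count} with $c=2^{-r-2}$.
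\end{proof}

For the application we need the bad fibres of $\pi$ to lie over an invariant closed set.

\begin{lemma}\label{lem:fibres}
There is a smooth dense open set $Y^\circ\subseteq Y$ with $g(Y^\circ)=Y^\circ$ such that, for every $y\in Y^\circ(\bk)$, the scheme-theoretic fibre $X_y$ is integral of dimension $r$, and $\pi$ is smooth and $f$ is \'etale at its generic point.
\end{lemma}

\begin{proof}
Let $G$ be the set of smooth points $y\in Y(\bk)$ such that $X_y$ is integral of dimension $r$. It contains all closed points of a dense open set. We have $X_y=f^{-1}(X_{g(y)})$ as schemes. The trace splits $\cO_X\to f_*\cO_X$, so $\cO_{X_{g(y)}}\to f_*\cO_{X_y}$ is injective. Thus $g(G)\subseteq G$.

The closure $C$ of $Y(\bk)\setminus G$ therefore satisfies $g^{-1}(C)\subseteq C$. The descending chain $g^{-n}(C)$ stabilises, so $g^{-1}(C)=C$. Put $Y^\circ=Y\setminus C$.

For $y\in Y^\circ(\bk)$, the local ring $\cO_{X,X_y}$ has dimension $\dim Y$, and its maximal ideal is generated by local parameters of $Y$ at $y$. Hence it is regular, and $\pi$ is smooth at the generic point of $X_y$. The same holds at $g(y)$, and $f^*$ carries the one system of parameters to the other. So $f$ is \'etale there.
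\end{proof}

\section{Dense orbits; Proofs of Theorems~\ref{thm:main}, \ref{thm:aut} and \ref{thm:entropy} and Corollary~\ref{cor}}

We begin with a fibrewise version of Amerik's construction \cite{Am}. The lemma applies to $\pi\colon X\to Y$ as in Lemma~\ref{lem:fibres}. It applies equally to the constant map from $X$ to a point, for which the conclusion of that lemma is trivial.

\begin{lemma}\label{lem:padic}
Let $y\in Y^\circ(\bk)$, and assume $\dim X_y\ge1$. There are a finitely generated field of definition $k_0\subseteq\bk$ for these data, a prime $p$, and an embedding $\overline{k_0}\subseteq\overline{\Q}_p$ with $k_0\subseteq\Q_p$, with the following property. There are infinitely many triples $(L,U,m)$, with $L/\Q_p$ finite and unramified, $U\subseteq X_y(L)$ a nonempty open set of smooth points, and $m\ge1$, such that for $x\in U\cap X(\overline{k_0})$:
\begin{enumerate}[label=(\arabic*)]
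\item $f$ is \'etale at every point of $O_f(x)$.
\item A Zariski-closed set containing $f^{mn}(x)$ for infinitely many $n$ contains $O_{f^m}(x)$.
\item The closure $Z$ of $O_{f^m}(x)$ is irreducible, is smooth at $x$, and satisfies $f^m(Z)=Z$.
\end{enumerate}
Moreover, $f$-orbits arising from different triples are disjoint.
\end{lemma}

\begin{proof}
Let $X^\circ\subseteq\pi^{-1}(Y^\circ)$ be the smooth locus of $\pi$. Let $X^{\circ\circ}\subseteq X^\circ\cap f^{-1}(X^\circ)$ be the locus where $f$ is \'etale. Then $X^\circ\to Y^\circ$ is smooth with geometrically irreducible fibres, and $X^{\circ\circ}\to Y^\circ$ is surjective. Spread out these smooth varieties, the maps $f,g,\pi$ and the point $y$ over a finitely generated ring $R\subseteq\bk$. By constructibility, all the stated properties persist after localising $R$. Let $k_0$ be the fraction field of $R$. Choose an embedding $R\subseteq\mathbb{Z}_p$ with $p\ge3$ \cite[Proposition 2.5.3.1]{BGT}, and extend it to $\overline{k_0}$.

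The reduction $\bar y\in Y^\circ(\mathbb{F}_p)$ is periodic under the automorphism $g$, say of period $a$. The map $f$ sends each fibre over this cycle dominantly to the next. So $f^a$ induces a dominant rational self-map of the geometrically irreducible variety $X^\circ_{\bar y}$. For such a map over $\overline{\mathbb{F}}_p$, every dense open set contains a periodic cycle; this is \cite[Corollary 2]{Am}, a consequence of Hrushovski's twisted Lang--Weil estimate. Thus there are infinitely many $f$-cycles in $X^{\circ\circ}(\overline{\mathbb{F}}_p)$ which meet $X^\circ_{\bar y}$.

Take such a cycle, of length $b$, and a point $\bar x\in X^\circ_{\bar y}(\mathbb{F}_q)$ on it. Let $L$ be unramified with residue field $\mathbb{F}_q$. Identify the residue disc of $\bar x$ in $X^\circ$ with $(p\cO_L)^{d}$, where $d=\dim X$. Its intersection $U$ with $X_y(L)$ is nonempty by Hensel's lemma. Assertion (1) and the disjointness follow by reduction modulo $p$.

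The map $z\mapsto p^{-1}f^b(pz)$ is given by restricted power series over $\cO_L$, and is an invertible affine map modulo $p$. So an iterate of it, corresponding to some $f^m$, is the identity modulo $p$. By \cite[Theorem 1]{Po}, the map $n\mapsto f^{mn}(x)$ is then given by power series converging on $\mathbb{Z}_p$. Closures of subsets of the orbit are defined over $\overline{k_0}$, so Strassmann's theorem gives (2).

By (2), $Z$ is irreducible, $f^m(Z)=Z$, and $f^{mn}(x)$ is a smooth point of $Z$ for some $n$. By (1), the differential of $f^{mn}$ embeds $T_xZ$ in $T_{f^{mn}(x)}Z$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X'\to X$ be the equivariant birational morphism obtained by normalising $X$ and then the graph of $\pi$. A dense orbit in $X$ lifts to a dense orbit in $X'$, which projects to a dense orbit in $Y$. For the converse we may assume $\deg f\geq2$, so that $r\ge1$. It suffices to find the required orbits in $X'$, inside an open set on which $X'\to X$ is an isomorphism. So we assume $X=X'$.

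Let $y\in Y(\bk)$ have a dense $g$-orbit. Its orbit under each $g^m$ is dense too. Also $y\in Y^\circ$, because $Y\setminus Y^\circ$ is closed and invariant. Take a triple $(L,U,m)$ from Lemma~\ref{lem:padic} and put $h=f^m$.

\smallskip\noindent\textbf{Step 1: the locus to be avoided.}
Let $E$ be the closure of the union of all subvarieties $Z\subsetneq X$ with $h^{-1}(Z)=Z$ and $\pi(Z)=Y$. Then $h(E)\subseteq E$, and $E\ne X$ by Theorem~\ref{thm:str} applied to $h$. The fibres $h^n(X_y)=X_{g^{mn}(y)}$ have dense union. Hence $X_y\not\subseteq E$.

\smallskip\noindent\textbf{Step 2: the choice of $x$.}
Adjoining a root of unity to $k_0$, we get a finitely generated field $k_1$ which is dense in $L$. Choose a finite surjective morphism $\rho\colon X_y\to\PP^r$ over $k_1$. Put $y'=g^{-m}(y)$ and
\[
\psi=\rho\circ h\colon X_{y'}\longrightarrow\PP^r .
\]
This is a finite surjective morphism from a geometrically integral $k_1$-variety. Let $C\subseteq\PP^r$ be the union of $\rho(E\cap X_y)$ and the image under $\psi$ of the points of $X_{y'}$ where $h$ is not \'etale. By Step 1 and Lemma~\ref{lem:fibres}, $C$ is a proper closed subset.

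The set $U$ is Zariski-dense in $X_y$, so $\rho$ is \'etale at one of its points. Hence $\rho(U)$ contains a ball $t^0+(p^N\cO_L)^r$ with $t^0\in k_1^r$. We claim that this ball contains a point $t\in k_1^r\setminus C$ such that $\psi^{-1}(t)$ is a single $\Gal(\overline{k_0}/k_1)$-orbit.

Indeed, for each $\epsilon\in\{\pm1\}^r$ the substitution $t_i=t^0_i+p^Ns_i^{\epsilon_i}$ is birational. The field $k_1$ is Hilbertian \cite[Chapter 13]{FJ}. So there is $s\in(k_1^\times)^r$ for which all $2^r$ resulting points $t$ lie outside $C$ and have irreducible fibre. For one $\epsilon$, all the $s_i^{\epsilon_i}$ lie in $\cO_L$. This proves the claim.

Choose $x\in U$ with $\rho(x)=t$. Then $x\in X(\overline{k_0})\setminus E$, and $h$ is \'etale at all points of $h^{-1}(x)\subseteq\psi^{-1}(t)$. A Galois automorphism carrying one point of $h^{-1}(x)$ to another fixes $x$. So $\Gal(\overline{k_0}/k_1(x))$ is transitive on $h^{-1}(x)$.

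\smallskip\noindent\textbf{Step 3: the orbit closure is totally invariant.}
Let $Z$ be the closure of $O_h(x)$. It is defined over $k_1(x)$, and $\pi(Z)=Y$. Since $x\in Z=h(Z)$, it contains a point of $h^{-1}(x)$, and hence all of them.

By Lemma~\ref{lem:padic}(3), $Z$ is smooth at $x$. Since $h$ is \'etale over $x$, the preimage $h^{-1}(Z)$ is smooth of dimension $\dim Z$ at each point of $h^{-1}(x)$. Thus $Z$ is the only component of $h^{-1}(Z)$ which meets $h^{-1}(x)$. On the other hand, $h$ is finite and $X$ is normal, so by going-down every component of $h^{-1}(Z)$ maps onto $Z$. Therefore $h^{-1}(Z)=Z$. As $x\notin E$, we conclude that $Z=X$.

\smallskip
Finally, let $C'\subsetneq X$ be closed. Apply Lemma~\ref{lem:padic}(2) to $f^{-i}(C')$ for $0\le i<m$. It shows that $f^n(x)\in C'$ for only finitely many $n$. So a tail of $O_f(x)$ lies in any prescribed dense open set. Varying the triple $(L,U,m)$ gives infinitely many disjoint dense orbits. The last assertions of the theorem follow from Remark~\ref{rem:factor}.
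\end{proof}

We now turn to automorphisms.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Let $d=\dim X$ and $\Lambda=\Lambda(f)$. Fix an ample divisor $H$ and put $H_j=(f^j)^*H$ for $j\in\mathbb{Z}$. By an \emph{average} we mean a rational convex combination of finitely many $H_j$, such as
\[
B_n=\frac1{2n+1}\sum_{|j|\le n}H_j .
\]
Let $\mathcal Z$ now be the set of subvarieties as in the statement which meet the smooth locus. For $Z\in\mathcal Z$, let $t(Z)$ be the supremum of $T(B,Z)$ over all averages $B$.

\smallskip\noindent\textbf{Step 1: $t(Z)$ is finite.}
Let $B$ be an average of the $H_j$ with $|j|\le n$, and put $A=B+H_n+H_{-n}$. Then $T(B,Z)\le T(A,Z)$. Write $e=\dim Z$.

Let $\mu\colon\widetilde X\to X$ be the normalised blow-up of $Z$, and $E$ its exceptional Cartier divisor. Let $E_0$ be the component of $E$ corresponding to $\mult_Z$. Choose a rational $\varepsilon>0$ with $\mu^*H-\varepsilon E$ nef. The automorphism $f$ lifts to $\widetilde X$ and preserves $E$, so $P=\mu^*A-\varepsilon E$ is nef. For $0\le D\sim_{\Q}A$ we have $\mu^*D\ge(\mult_ZD)E_0$. Intersecting with $(\mu^*A+P)^{d-1}$ gives
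\[
(\mult_ZD)\;E_0\cdot(\mu^*A)^e\cdot P^{d-1-e}\ \le\ \mu^*A\cdot(\mu^*A+P)^{d-1}\ \le\ 2^{d-1}A^d .
\]
The intersection number on the left equals $\varepsilon^{d-1-e}A^e\cdot Z$. So it is enough to bound $A^d/(A^e\cdot Z)$ independently of $n$ and $B$.

Choose $i$ with $\lambda_i(f|_Z)\ge\Lambda$. By \eqref{eq:deg},
\[
A^e\cdot Z\ \ge\ H_n^i\cdot H_{-n}^{e-i}\cdot Z=\deg_i(f^{2n}|_Z)\ \ge\ c_Z\Lambda^{2n}.
\]
To bound $A^d$, expand $A$ in an eigenbasis of $f^*$. An eigenvector with eigenvalue $\alpha$ has coefficient $O(\max(|\alpha|,|\alpha|^{-1})^n)$. Consider a nonzero product $v_1\cdots v_d$ of basis vectors, with eigenvalues $\alpha_1,\dots,\alpha_d$. Then $\alpha_1\cdots\alpha_d=1$. Suppose $\alpha_1,\dots,\alpha_k$ are those of modulus $>1$, and put $\beta=|\alpha_1\cdots\alpha_k|$. This product contributes $O(\beta^{2n})$ to $A^d$. Writing each $v_j$ as a combination of ample classes, we see that
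\[
\beta^n|v_1\cdots v_d|=|(f^n)^*(v_1\cdots v_k)\cdot v_{k+1}\cdots v_d|=O(\deg_k(f^n)).
\]
So $\beta\le\Lambda$, and $A^d=O(\Lambda^{2n})$, as required.

\smallskip\noindent\textbf{Step 2: passing to a common average.}
Let $S\subseteq\mathcal Z$ be finite, and let $D\ge0$ be $\Q$-linearly equivalent to an average. We claim that for all large $n$ there is $0\le D'\sim_{\Q}B_n$ with
\begin{equation}\label{eq:half}
\mult_ZD'=\tfrac12\mult_ZD\qquad\text{for all }Z\in S.
\end{equation}
Suppose the average involves only the $H_j$ with $|j|\le k$. Let $D''$ be the mean of the $(f^j)^*D$ for $|j|\le n-k$. It has the same multiplicities as $D$ along the members of $S$. Its class is a combination of the $H_j$, $|j|\le n$, with coefficients at most $1/(2n-2k+1)$. So $B_n-\frac12D''$ is ample for $n>2k$. Adding a general effective representative of this ample class to $\frac12D''$ gives $D'$.

In particular, $T(B_n,Z)\ge t(Z)/3$ for all $Z\in S$ and all large $n$.

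\smallskip\noindent\textbf{Step 3: the determinant.}
Fix such an $n$, and take $l$ as in Lemma~\ref{lem:basis} for $B_n$ and all $Z\in S$. Let $s_1,\dots,s_M$ be a basis of $H^0(X,lB_n)$. Consider
\[
\Delta=\det\bigl((f^j)^*s_i\bigr)_{1\le i\le M,\ 0\le j<M}\ \in\ H^0\Bigl(X,\ l\sum_{j=0}^{M-1}(f^j)^*B_n\Bigr).
\]
Elements of a difference field which are linearly independent over the fixed field have nonzero Casoratian \cite{Co}. As $\bk(X)^f=\bk$, we get $\Delta\ne0$. The divisor $D=\dv(\Delta)/(lM)$ is effective, independent of the basis, and $\Q$-linearly equivalent to an average. Since $f(Z)=Z$, we have $\mult_Z\Delta\ge\sum_i\mult_Zs_i$. Choosing the basis separately for each $Z$ gives
\[
\mult_ZD\ge2^{-d-2}\,t(Z)/3\qquad\text{for all }Z\in S.
\]

\smallskip\noindent\textbf{Step 4: conclusion.}
Suppose the members of $\mathcal Z$ have dense union. Given $Z_1,\dots,Z_{i-1}$, let $D_i$ be the divisor of Step 3 for this set, and choose $Z_i\in\mathcal Z$ not contained in $\Supp D_i$. For any $N$, apply \eqref{eq:half} to $D_1,\dots,D_N$, with $S=\{Z_1,\dots,Z_N\}$ and one large $n$. The resulting divisors satisfy the hypothesis of Lemma~\ref{lem:count} with $B=B_n$ and $c=2^{-d-5}$. This is a contradiction for large $N$.
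\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aut}]
A closed set $Z$ with $f(Z)\subseteq Z$ satisfies $f(Z)=Z$. So $f$ and $f^{-1}$ have the same orbit closures. Also $\lambda_i(f^{-1})=\lambda_{d-i}(f)$. We may thus assume $\lambda_1(f)\ge\lambda_2(f)$, and then $\lambda_1(f)=\Lambda(f)$ by log-concavity.

Suppose $\bk(X)^f=\bk$. Apply Lemma~\ref{lem:padic} to the constant map to obtain $(L,U,m)$, and put $\varphi=f^m$. The field $\bk(X)^{\varphi}$ is algebraic over $\bk(X)^f$, so it is $\bk$. Let $E\subsetneq X$ be the closed set given by Theorem~\ref{thm:entropy} for $\varphi$, and put $\lambda=\lambda_1(\varphi)$. It suffices to find an algebraic point $x\in U\setminus E$ such that the closure $Z$ of $O_\varphi(x)$ has $\Lambda(\varphi|_Z)\ge\lambda$. If $\lambda=1$, any algebraic point of $U\setminus E$ will do.

Let $\lambda>1$. Take a nonzero nef class $\theta$ with $\varphi^*\theta=\lambda\theta$, a Weil height $h_\theta$ for it, and an ample height $h_H\ge1$. By \cite[Theorem 5]{KS}, the limit $\hat h=\lim_n\lambda^{-n}h_\theta\circ\varphi^n$ exists, and $\hat h=h_\theta+O(\sqrt{h_H})$.

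As in the proof of Theorem~\ref{thm:main}, choose a number field $k_1$ dense in $L$ and a finite surjection $\rho\colon X\to\PP^d$ over $k_1$. Let $\ell$ be a general line over $k_1$ through the interior of $\rho(U)$. The curve $C=\rho^{-1}(\ell)$ is irreducible, is not contained in $E$, and has $\theta\cdot C>0$. The points of $U$ lying over $\ell(k_1)$ have unbounded height, by Northcott's theorem. Along them, $h_\theta/h_H$ tends to $(\theta\cdot C)/(H\cdot C)>0$. So one of them, say $x$, lies outside $E$ and has $\hat h(x)>0$.

It follows that $h_H(\varphi^n(x))\ge c\lambda^n$ for some $c>0$ and all large $n$. The growth rate of heights along an orbit in $Z$ is at most $\lambda_1(\varphi|_Z)$ \cite[Proposition 3.11]{JSXZ}. Hence $\lambda_1(\varphi|_Z)\ge\lambda$, and $Z=X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorem~\ref{thm:main}, it is enough to know Conjecture~\ref{conj} for $(Y,g)$. It is trivial for points and elementary for curves. It holds for surfaces by \cite{Xi,JXZ}, and for abelian varieties by \cite{GS}. Case (4) follows from \cite[Theorem 1.6]{MX} and Theorem~\ref{thm:aut}.

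It remains to check the classes named in (1) and (2). If $\deg f\ge2$, then $\dim Y<\dim X$. So $Y$ is a point if $f$ is primitive, and $\dim Y\le2$ if $\dim X=3$. If $f$ is int-amplified, then so is $g$, and an int-amplified endomorphism of a variety of positive dimension has degree $\geq2$ \cite[\S3]{Me}. Hence $Y$ is a point. Polarized endomorphisms are int-amplified.
\end{proof}

\end{document}
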